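\documentclass{amsart}
\usepackage{amssymb,esint}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\RCD}{\mathrm{RCD}}
\newcommand{\V}{\mathrm{V}}

\begin{document}
\title[Growth of the scalar curvature integral]{Growth of the scalar curvature integral under nonnegative Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On a complete $n$-manifold with nonnegative Ricci curvature, the integral of the scalar curvature over a ball of radius $R$ is proved to be $O(R^{n-1+\varepsilon})$ for every $\varepsilon>0$. It is $O(R^{n-2+\varepsilon})$ if the scalar curvature has a positive lower bound, and at most $(8\pi\omega_{n-2}+o(1))R^{n-2}$ if it has an upper bound as well. The last constant is sharp.
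\end{abstract}

\maketitle

\section{Introduction}

By a theorem of Cohn-Vossen, a complete noncompact surface of nonnegative curvature has total curvature at most $2\pi$. Yau \cite{Y} asked whether a scale invariant bound of this kind survives in higher dimensions.

\begin{question}\label{QY}
Let $(M^n,g)$ be complete with $\Ric\geq 0$ and scalar curvature $S$. Is $\int_{B_p(R)}S=O(R^{n-2})$ as $R\to\infty$?
\end{question}

We write $\V(p,R)$ for the volume of the geodesic ball $B_p(R)$ and $\omega_k$ for the volume of the unit ball in $\mathbb R^k$. Manifolds are connected, and $n\geq3$.

Munteanu and Wang \cite{MW} obtained the sharp asymptotic bound $8\pi R$ on one-ended three-manifolds for which $S$ lies between two positive constants. In general the answer is negative in every dimension $n\geq 3$, by examples of Hao and Zhu \cite{HZ}, Xu \cite{X1} and Cheng \cite{Ch}. It remains to find how fast the integral can grow, and what becomes of the theorem of \cite{MW} when $n>3$. Our main result addresses both problems.

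\begin{theorem}\label{A}
Let $(M^n,g)$ be a complete noncompact manifold with $\Ric\geq0$, and let $p\in M$ and $\varepsilon>0$.
\begin{enumerate}
\item[(i)] As $R\to\infty$, we have $\int_{B_p(R)}S=O(R^{n-1+\varepsilon})$.
\item[(ii)] If $\inf S>0$, then $\int_{B_p(R)}S=O(R^{n-2+\varepsilon})$.
\item[(iii)] If $\inf S>0$ and $\sup S<\infty$, then
\[
\limsup_{R\to\infty}\frac1{R^{n-2}}\int_{B_p(R)}S\leq 8\pi\omega_{n-2}.
\]
\end{enumerate}
\end{theorem}

Thus the exponent in Question \ref{QY} is never wrong by more than one, and it is correct when $S$ is uniformly positive. Equality holds in (iii) for $\mathbb S^2\times\mathbb R^{n-2}$. For $n=3$ the constant is $16\pi$, because two ends are allowed. We have not been able to remove the $\varepsilon$, and propose the following.

\begin{conjecture}
Parts (i) and (ii) of Theorem \ref{A} hold with $\varepsilon=0$.
\end{conjecture}

The closest earlier result is due to Hu, Huang and Liu \cite[Theorem A]{HHL}. Sharpening the noncollapsed estimate of Xu \cite{X2}, they proved that on any complete manifold with $\Ric\geq0$,
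\begin{equation}\label{HHL}
\int_{B_x(r)}S\leq C(n)\,\frac{r^{2n-2}}{\V(x,r)}\qquad\text{for all }x\in M,\ r>0.
\end{equation}
Since volume may grow only linearly, this gives $O(R^{2n-3})$ in the setting of (i). We take \eqref{HHL} as an input and show that, up to an arbitrarily small power, the volume in it may be measured at any smaller scale. Let
\[
\overline{\V}(p,R;\rho):=\exp\fint_{B_p(R)}\ln \V(y,\rho)\,dy .
\]

\begin{theorem}\label{B}
Let $(M^n,g)$ be a complete noncompact manifold with $\Ric\geq0$. For each $\varepsilon>0$ there is $C=C(n,\varepsilon)$ such that, for all $p\in M$ and $\rho,r\in(0,R]$,
\begin{align}
\fint_{B_p(R)}S&\leq C\left(\frac{R^n}{\V(p,R)}\right)^{\varepsilon}\frac{\rho^{2n-2}}{\overline{\V}(p,R;\rho)^2},\label{B1}\\
\int_{B_p(R)}S&\leq C\left(\frac{R^n}{\V(p,R)}\right)^{\varepsilon}\frac{(rR)^{n-1}}{\V(p,r)}.\label{B2}
\end{align}
\end{theorem}

Part (i) of Theorem \ref{A} follows from \eqref{B2} with $r=1$, and part (ii) will come from \eqref{B1} with $\rho=1$.

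Let us describe the proofs. Denote by $H_s(x,y)$ the heat kernel and by $P_s$ the heat semigroup, and put
\[
h_s(x):=-\int_M H_s(x,y)\ln H_s(x,y)\,dy,\qquad \alpha_s:=2s\,\partial_sh_s .
\]
The entropy $h_s(x)$ is a smooth substitute for $\ln\V(x,\sqrt s)$, and $n-\alpha_s$ may be thought of as the number of dimensions which are collapsed at scale $\sqrt s$. Our starting point is the following inequality.

\begin{lemma}\label{key}
Let $(M^n,g)$ be complete with $\Ric\geq 0$. For every Lipschitz function $v$, every $s>0$ and every $\lambda\in\mathbb R$,
\[
\left|\nabla\left(P_sv+2\lambda s\,h_s\right)\right|^2\leq P_s|\nabla v|^2+2\lambda^2s\,(n-\alpha_s).
\]
\end{lemma}

Suppose that $m$ dimensions collapse, and think of the limit $Y$ of $h_s$ as the logarithm of the volume of the fibers. The lemma says, in effect, that the limit space has Ricci curvature at least $\frac1m\,dY\otimes dY$. Following geodesics up to their endpoints, we deduce that $e^{-\beta Y}$ is locally integrable for $\beta<2/\sqrt m$. On the other hand, \eqref{HHL} bounds the mean of $S$ on a ball by the inverse square of the volume. The two exponents agree when $m=1$. We reach this situation in every ball by averaging $h_s$ over $s$ with a suitable weight, and Theorem \ref{B} follows by iteration.

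Part (iii) does not use \eqref{HHL}. Gromov's conjectured bound $\V(x,R)\leq C(n)R^{n-2}/\inf S$ was proved by Ge \cite{Ge}, Kong and Zhu \cite{KZ} and Antonelli \cite{An}, and its sharp asymptotic constant was found by Li and Li \cite{LL}. Their result gives (iii) with the extra factor $\sup S/\inf S$. To remove this factor, we apply the Gauss-Bonnet theorem on two-dimensional fibers, which bounds the integral by $8\pi$ times the Hausdorff measure of the unit ball of an asymptotic cone. The obstacle is that the area of the fibers might vary, and then Bishop's inequality is not available for that measure. A monotonicity formula for $h_s$ rules this out.

Several ideas are borrowed. Lemma \ref{key} is derived from the gradient estimate of Bakry and Ledoux \cite{BL}. Section \ref{3} uses Kuwada's duality \cite{K} and the deformation of geodesics by Daneri and Savar\'e \cite{DS}, and Lemma \ref{contr} is analogous to the dimensional contraction in \cite{BGG}. The monotonicity formula is a relative of the Blachman-Stam inequality \cite{Bl}. Almost monotone versions of it appear in \cite{LL} and \cite{Z}; what we add is an exact remainder. The first step in the proof of Proposition \ref{cone} and the use of the Gauss-Bonnet theorem on a limiting fiber also have counterparts in \cite{LL}.

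\begin{remark}\label{sharp}
Passing to $M\times\mathbb R$ shows that \eqref{B2} also holds for compact $M$. Hence the constant in (i), for $R\geq 1$, depends only on $n$, $\varepsilon$ and a lower bound for $\V(p,1)$. In this uniform form the exponent $n-1$ is optimal for every $n$, by the examples at the end of Section \ref{4}. We do not construct a single manifold which attains it.
\end{remark}

Section \ref{2} contains the estimates for $h_s$, and Section \ref{3} the exponential integrability. Theorem \ref{B} and parts (i) and (ii) of Theorem \ref{A} are proved in Section \ref{4}, and part (iii) in Section \ref{5}.

\section{Estimates for the heat kernel entropy}\label{2}

From now on $M$ is complete and noncompact with $\Ric\geq0$. In this section $C$ and $c$ are positive constants depending only on $n$. We use the two-sided Gaussian bounds of Li and Yau \cite{LY}, and the fact that $s|\nabla\ln H_s|^2$ and $s|\partial_s\ln H_s|$ are bounded by a fixed polynomial in $d(x,y)/\sqrt s$; see \cite[Lemma 2.2]{LL}. These bounds justify the integrations by parts below, and they give
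\begin{equation}\label{hV}
|h_s(x)-\ln\V(x,\sqrt s)|\leq C.
\end{equation}

Put $f_{x,s}:=-\ln H_s(x,\cdot)$. Derivatives never act on the subscript $x$. Integrating by parts and using $P_s1=1$, we have at the point $x$
\begin{equation}\label{id}
\begin{gathered}
\nabla P_sf_{x,s}=\nabla h_s,\qquad P_s\langle\nabla f_{x,s},\nabla v\rangle=\Delta P_sv,\\
P_s|\nabla f_{x,s}|^2=\Delta P_sf_{x,s}=\frac{\alpha_s}{2s}.
\end{gathered}
\end{equation}
In particular $\alpha_s\geq0$. Let
\[
Q_s(v,w):=P_s\langle\nabla v,\nabla w\rangle-\langle\nabla P_sv,\nabla P_sw\rangle,\qquad Q_s(v):=Q_s(v,v).
\]
The estimate of \cite{BL} reads
\begin{equation}\label{BL}
Q_s(v)\geq\frac{2s}{n}(\Delta P_sv)^2 .
\end{equation}
By a cut-off argument it applies whenever $v$ and $|\nabla v|$ have polynomial growth. From \eqref{id} we obtain, at $x$,
\begin{equation}\label{Qf}
Q_s(f_{x,s},v)=\Delta P_sv-\langle\nabla h_s,\nabla P_sv\rangle,\qquad Q_s(f_{x,s})\leq\frac{\alpha_s}{2s}.
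\end{equation}
For $v\in C_c^\infty(M)$, the spectral theorem gives
\begin{equation}\label{spec}
\int_MQ_s(v)\leq 2s\|\Delta v\|_2^2,\qquad \|\nabla(v-P_sv)\|_2^2\leq s\|\Delta v\|_2^2 .
\end{equation}

\begin{proof}[Proof of Lemma \ref{key}]
Apply \eqref{BL} at $x$ to $v+2\lambda sf_{x,s}$, and use $z^2/n\geq2\lambda z-n\lambda^2$. By \eqref{id},
\begin{align*}
|\nabla(P_sv+2\lambda sh_s)|^2&\leq P_s|\nabla v|^2+4\lambda s\Delta P_sv+2\lambda^2s\alpha_s-\frac{2s}n(\Delta P_sv+\lambda\alpha_s)^2\\
&\leq P_s|\nabla v|^2+2\lambda^2s(n-\alpha_s).\qedhere
\end{align*}
\end{proof}

Viewing the lemma as a quadratic inequality in $\lambda$, we find
\begin{equation}\label{cons}
\alpha_s\leq n,\qquad|\nabla h_s|^2\leq\frac n{2s},\qquad\langle\nabla h_s,\nabla P_sv\rangle^2\leq\frac n{2s}Q_s(v).
\end{equation}

\begin{lemma}\label{BMO}
Let $s,r>0$ and $\tilde h_s:=h_s-\fint_{B_x(r)}h_s$. For $L\geq1$ and $r^2\leq t\leq2r^2$,
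\[
\fint_{B_x(Lr)}\tilde h_s^2\leq C(1+\ln L)^2\qquad\text{and}\qquad|P_t\tilde h_s(x)|\leq C.
\]
\end{lemma}

\begin{proof}
By \eqref{spec} and \eqref{cons}, $\|\langle\nabla h_s,\nabla v\rangle\|_2\leq C\|\Delta v\|_2$. So for any ball $B$,
\[
\left|\int_Bh_s\Delta v\right|\leq C\,\V(B)^{1/2}\|\Delta v\|_2\qquad\text{for all }v\in C_c^\infty(B).
\]
The orthogonal complement of $\Delta C_c^\infty(B)$ in $L^2(B)$ consists of harmonic functions. Hence on $B_j:=B_x(2^jr)$ there is a harmonic $u_j$ with $\fint_{B_j}(h_s-u_j)^2\leq C$. The mean value inequality and the Cheng-Yau estimate give
\[
|\nabla(u_{j+1}-u_j)|\leq C2^{-j}r^{-1}\quad\text{on }B_0,\qquad j\geq1.
\]
They also give $\nabla u_j\to0$ on $B_0$, because $|h_s|$ grows at most logarithmically by \eqref{hV}. Therefore $|\nabla u_1|\leq C/r$ on $B_0$, which proves the first estimate for $L=1$. The general case follows by comparing the means over successive balls $B_j$. The second estimate then follows from the Gaussian upper bound.
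\end{proof}

We turn to the monotonicity formula. Fix $p$, write $f_t:=f_{p,t}$, and define
\begin{gather*}
w_x:=(t+s)f_{t+s}-sf_{x,s},\\
D(t,s):=\int_M\left(Q_s(w_x)+|\nabla P_sw_x-t\nabla f_t|^2\right)(x)\,H_t(p,x)\,dx\geq0 .
\end{gather*}

\begin{proposition}\label{mono}
For $0<r\leq R$,
\[
2P_{R^2}h_{rR}(p)=\ln\V(p,r)+\ln\V(p,R)+\int_{r^2}^{R^2}\frac{D(t,r\sqrt t)}{r\sqrt t}\,\frac{dt}t+O(1),
\]
where $|O(1)|\leq C$. In particular,
\begin{equation}\label{three}
\overline{\V}(p,R;\sqrt{rR})^2\geq c\,\V(p,r)\,\V(p,R).
\end{equation}
\end{proposition}

\begin{proof}
Put $T:=t+s$, $I(t):=\partial_th_t(p)$ and $\eta(t,s):=P_th_s(p)$. By \eqref{id} and the semigroup property,
\[
\int_MP_s|\nabla w_x|^2(x)H_t(p,x)\,dx=T^2I(T)-2TsI(T)+s^2\partial_s\eta .
\]
At $x$ we have $\nabla P_sw_x=\nabla(TP_sf_T-sh_s)$. Integration by parts yields
\[
\int_M\langle\nabla P_sw_x,\nabla f_t\rangle(x)H_t(p,x)\,dx=TI(T)-s\,\partial_t\eta .
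\]
With $J(t):=t^2I(t)$, it follows that
\[
D(t,s)=J(t)-J(t+s)+s^2\partial_s\eta+2st\,\partial_t\eta .
\]
By scaling we may take $r=1$. Along $s=\sqrt t$ this identity becomes
\begin{equation}\label{deta}
2\frac d{dt}\eta(t,\sqrt t)=t^{-3/2}\left(J(t+\sqrt t)-J(t)+D(t,\sqrt t)\right).
\end{equation}
Now $0\leq J(t)\leq nt/2$, and the substitution $T=t+\sqrt t$ gives
\[
t^{-3/2}dt=\left(T^{-3/2}+T^{-2}+O(T^{-5/2})\right)dT .
\]
Consequently
\[
\int_1^{R^2}\frac{J(t+\sqrt t)-J(t)}{t^{3/2}}\,dt=\int_1^{R^2}\frac{J(T)}{T^2}\,dT+O(1)=h_{R^2}(p)-h_1(p)+O(1).
\]
Integrate \eqref{deta}, noting that $\eta(1,1)=\ln\V(p,1)+O(1)$. This proves the formula, and \eqref{three} follows by \eqref{hV} and Lemma \ref{BMO}.
\end{proof}

\section{Size of the collapsed region}\label{3}

This section is devoted to the following estimate. It is essential that $C_0$ does not depend on $\Lambda$.

\begin{proposition}\label{exp}
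Let $1\leq m\leq2$ and $0<\beta<2/\sqrt m$. There is $C_0=C_0(n,m,\beta)$, and for each $\Lambda\geq2$ there is $\delta=\delta(n,m,\beta,\Lambda)\in(0,1/\Lambda)$, with the following property. Let $B=B_x(r)\subset M$, and let $\psi$ be a $C^1$ probability density on $(-\infty,\ln(\delta r)]$ with
\begin{equation}\label{psi}
|\psi'|\leq n\delta\psi\qquad\text{and}\qquad\int\psi(\sigma)\left(\fint_B(n-\alpha_{e^{2\sigma}})\right)d\sigma\leq m .
\end{equation}
Then $Y:=\int\psi(\sigma)\left(h_{e^{2\sigma}}-\fint_Bh_{e^{2\sigma}}\right)d\sigma$ satisfies
\begin{equation}\label{expest}
\fint_{B_x(2r)}\exp\left(-\beta\fint_{B_y(r/\Lambda)}Y\right)dy\leq C_0 .
\end{equation}
\end{proposition}

The proof is by compactness. Take $r=1$ and consider any sequence of data $(M_i,x_i,\psi_i)$ satisfying the hypotheses with $\delta_i\to0$. After normalizing the unit balls to have measure one, a subsequence converges in the pointed measured Gromov-Hausdorff sense to a noncompact $\RCD(0,n)$ space $(X,d,\nu,o)$. The heat kernels converge locally uniformly \cite{AHT}. By Lemma \ref{BMO}, we may assume that $Y_i$ converges weakly in $L^2_{\rm loc}$ to a function $Y$ with
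\begin{equation}\label{YL2}
\fint_{B_o(L)}Y^2\leq C(1+\ln L)^2\qquad\text{for }L\geq1 .
\end{equation}
Let $W$ be the quadratic Wasserstein distance. For $0<t<1$ set $Y^t:=\fint_{t^2}^tP_\tau Y\,d\tau$, so that $Y^t\to Y$ in $L^1_{\rm loc}$ as $t\to0$.

\begin{lemma}\label{contr}
For probability measures $\mu,\mu'$ of bounded support in $X$,
\[
W^2(P_t\mu,P_t\mu')\leq W^2(\mu,\mu')-\frac{2(t-t^2)}m\left(\int Y^t\,d(\mu-\mu')\right)^2 .
\]
\end{lemma}

\begin{proof}
We first work on $M_i$. Write $s=e^{2\sigma}$, $\tilde h_s=h_s-\fint_{B_{x_i}(1)}h_s$ and $m_i:=\int\psi_i(n-\alpha_s)\,d\sigma$. As $\partial_\sigma h_s=\alpha_s$, \eqref{psi} gives
\[
m_i\leq m-\int\psi_i\,\partial_\sigma\tilde h_s\,d\sigma=m-\psi_i(\ln\delta_i)\,\tilde h_{\delta_i^2}+\int\psi_i'\,\tilde h_s\,d\sigma .
\]
Since $\psi_i(\ln\delta_i)\leq\int|\psi_i'|\leq n\delta_i$, Lemma \ref{BMO} shows that $(m_i-m)_+\to0$ in $L^2_{\rm loc}$.

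Let $N:=\lfloor(t-t^2)/s\rfloor$ and $A_s:=s\sum_{j=0}^{N-1}P_{t^2+js}$. Starting from $P_{t-t^2-Ns}v$, apply Lemma \ref{key} $N$ times and then apply $P_{t^2}$. Together with $|\nabla P_\tau v|^2\leq P_\tau|\nabla v|^2$, this gives
\[
|\nabla(P_tv+2\lambda A_s\tilde h_s)|^2\leq P_t|\nabla v|^2+2\lambda^2A_s(n-\alpha_s).
\]
Averaging against $\psi_i$, we obtain
\begin{equation}\label{iter}
|\nabla(P_tv+2\lambda Z_i)|^2\leq P_t|\nabla v|^2+2\lambda^2U_i ,
\end{equation}
where $Z_i:=\int\psi_iA_s\tilde h_s\,d\sigma$ and $U_i:=\int\psi_iA_s(n-\alpha_s)\,d\sigma$. The operator $A_s$ is a Riemann sum for $\int_{t^2}^tP_\tau\,d\tau$ of mesh $s\leq\delta_i^2$. By the bound on $\partial_\tau H_\tau$ and Lemma \ref{BMO}, we have locally uniformly
\[
Z_i\to(t-t^2)Y^t,\qquad\limsup U_i\leq m(t-t^2).
\]

Now we argue as in \cite{K}. Let $v_\tau$ be the Hopf-Lax solution of $\partial_\tau v_\tau+\frac12|\nabla v_\tau|^2=0$ with bounded Lipschitz initial value, and let $\gamma:[0,1]\to M_i$ be a minimizing geodesic from $x$ to $y$. By \eqref{iter}, for almost every $\tau$,
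\[
\frac d{d\tau}(P_tv_\tau+2\lambda Z_i)(\gamma(\tau))\leq\frac12d^2(x,y)+\lambda^2U_i(\gamma(\tau)).
\]
Integrating in $\tau$ and using Kantorovich duality,
\[
\frac12W^2(P_t\delta_x,P_t\delta_y)+2\lambda\left(Z_i(y)-Z_i(x)\right)\leq\frac12d^2(x,y)+\lambda^2\max_\gamma U_i .
\]
Let $i\to\infty$, using the lower semicontinuity of $W$, and optimize in $\lambda$. This proves the lemma for Dirac masses. The general case follows by integrating over an optimal plan for $(\mu,\mu')$ and applying the Cauchy-Schwarz inequality.
\end{proof}

Two standard properties of $X$ are needed next. For $\mu=\varrho\nu$ let $\mathcal E(\mu):=-\int\varrho\ln\varrho\,d\nu$. For measures of finite entropy and second moment, $\mathcal E(P_t\mu)\to\mathcal E(\mu)$ as $t\to0$, and the evolution variational inequality \cite{AGMR} gives
\begin{equation}\label{EVI}
W^2(P_t\mu,\mu')\leq W^2(\mu,\mu')+2t\left(\mathcal E(P_t\mu)-\mathcal E(\mu')\right).
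\end{equation}
Also, $X$ has polar coordinates about every point $p$ \cite{CM1,CM2}. That is, up to a null set $X$ is a disjoint union of unit speed minimizing geodesics $\gamma_q:(0,L_q)\to X$ issuing from $p$, with $L_q\leq\infty$, and
\begin{equation}\label{polar}
d\nu=\mathcal J_q(r)\,dr\,dq,\qquad\text{where }\mathcal J_q^{1/(n-1)}\text{ is positive and concave on }(0,L_q).
\end{equation}

\begin{lemma}\label{tail}
For $N\geq1$, the set $E:=\{x\in B_o(3):Y(x)\leq-N\}$ satisfies
\[
\nu(E)\leq C(n)\,Ne^{-2N/\sqrt m}.
\]
\end{lemma}

\begin{proof}
Let $a<0<c<b$, and let $(\mu_\tau)_{a\leq\tau\leq b}$ be a constant speed $W$-geodesic of measures with bounded densities and supports. Put $\mathcal E(\tau):=\mathcal E(\mu_\tau)$ and $y(\tau):=\int Yd\mu_\tau$. We claim that
\begin{equation}\label{tent}
(y(c)-y(0))^2\leq m\ln\frac{c-a}{|a|}\cdot\left(\mathcal E(c)-\mathcal E(a)+\frac{c-a}{b-c}\left(\mathcal E(c)-\mathcal E(b)\right)\right).
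\end{equation}

Let $\phi$ equal $\tau-a$ on $[a,c]$, be affine on $[c,b]$ and vanish at $b$. Take a partition $(\tau_j)$ of $[a,b]$ containing $0$ and $c$, and indicate values at $\tau_j$ by the subscript $j$. Apply Lemma \ref{contr} for the shorter of the times $t\phi_j$ and $t\phi_{j+1}$, and \eqref{EVI} for their difference. As $t\to0$,
\begin{align*}
W^2(P_{t\phi_j}\mu_j,P_{t\phi_{j+1}}\mu_{j+1})\leq{}&W^2(\mu_j,\mu_{j+1})-\frac{2t}m\min\{\phi_j,\phi_{j+1}\}(y_{j+1}-y_j)^2\\
&+2t(\phi_{j+1}-\phi_j)(\mathcal E_{j+1}-\mathcal E_j)+o(t).
\end{align*}
Divide by $\tau_{j+1}-\tau_j$ and sum. The endpoints have not moved, so the left side is at least $W^2(\mu_a,\mu_b)/(b-a)$. This equals the sum of the first terms on the right. Hence
\[
\frac1m\sum_{0\leq\tau_j<c}(\tau_j-a)\frac{(y_{j+1}-y_j)^2}{\tau_{j+1}-\tau_j}\leq\mathcal E(c)-\mathcal E(a)+\frac{c-a}{b-c}\left(\mathcal E(c)-\mathcal E(b)\right).
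\]
The claim follows from the Cauchy-Schwarz inequality on letting the mesh tend to zero.

We next choose a pole. Fix $o'$ with $d(o,o')=6$. For $p\in B_{o'}(1)$ and $x=\gamma_q(r)\in B_o(3)$ we have $2\leq r\leq10$, and we put $T_\tau x:=\gamma_q(r-\tau)$. For $\frac12\leq c\leq 1$, the point $T_cx\in B_o(4)$ lies on the geodesic from $x$ to $p$, at a fraction between $\frac1{20}$ and $\frac12$ of its length. Polar coordinates about $x$ and \eqref{YL2} therefore give
\[
\int_{B_{o'}(1)}\int_{1/2}^1|Y(T_cx)|\,dc\,d\nu(p)\leq C\int_{B_o(4)}|Y|\,d\nu\leq C
\]
for almost every $x$. So there are a point $p$ and a set $E'\subset E$ with $\nu(E')\geq\frac12\nu(E)$ such that
\begin{equation}\label{mid}
\int_{1/2}^1|Y(T_cx)|\,dc\leq C\qquad\text{for all }x\in E'.
\end{equation}

For $x=\gamma_q(r)$ let $l(x):=\min\{1,L_q-r\}$. If $A\subset B_o(3)$ and $l\leq\eta\leq1$ on $A$, then
\begin{equation}\label{sweep}
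\int_{1/2}^1\nu(T_cA)\,dc\leq C\eta .
\end{equation}
This is trivial for $\eta=1$. For $\eta<1$, it holds because $\gamma_q(r')\in T_cA$ forces $L_q-\eta\leq r'+c\leq L_q$. By \eqref{polar}, $\nu(A)\leq C\nu(T_cA)$, so that
\begin{equation}\label{short}
\nu\left(B_o(3)\cap\{l\leq\eta\}\right)\leq C\eta .
\end{equation}

Now suppose that $A:=E'\cap\{\eta/2<l\leq\eta\}$ has positive measure. Take $a=-\eta/4$ and $b=3/2$, and let $\mu_\tau$ be the image under $T_\tau$ of the normalized restriction of $\nu$ to $A$. This is a $W$-geodesic, since each point moves at unit speed and the $1$-Lipschitz function $d(p,\cdot)$ decreases at unit speed. By \eqref{mid} and \eqref{sweep}, there is $c\in[\frac12,1]$ with
\[
y(c)\geq-C,\qquad\mathcal E(c)\leq\ln\nu(T_cA)\leq\ln(C\eta).
\]
For $\gamma_q(r)\in A$, the concavity in \eqref{polar} gives
\[
\mathcal J_q(r-a)\geq2^{1-n}\mathcal J_q(r),\qquad\mathcal J_q(r-b)\geq4^{1-n}\mathcal J_q(r-c).
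\]
Thus $\mathcal E(a)\geq\ln\nu(A)-C$ and $\mathcal E(b)\geq\mathcal E(c)-C$. In the same way all $\mu_\tau$ have bounded density. Inequality \eqref{tent} becomes
\[
(y(c)-y(0))^2\leq m\,\ln\frac5\eta\cdot\ln\frac{C\eta}{\nu(A)} .
\]
Since $y(0)\leq-N$, the arithmetic-geometric mean inequality yields
\[
N-C\leq\frac{\sqrt m}2\ln\frac{5C}{\nu(A)},\qquad\text{that is,}\qquad\nu(A)\leq Ce^{-2N/\sqrt m}.
\]
Sum this over the dyadic values $\eta\in[e^{-2N},1]$, and use \eqref{short} for the rest of $E'$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{exp}]
By Lemma \ref{tail}, $\int_{B_o(3)}e^{-\beta Y}d\nu\leq C(n,m,\beta)$. Fix $\Lambda$. The means of $Y_i$ over balls of radius $1/\Lambda$ converge locally uniformly. By Jensen's inequality and doubling, the left side of \eqref{expest} therefore converges to a number which is at most
\[
\fint_{B_o(2)}\left(\fint_{B_y(1/\Lambda)}e^{-\beta Y}d\nu\right)d\nu(y)\leq C(n)\int_{B_o(3)}e^{-\beta Y}d\nu\leq C'(n,m,\beta).
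\]
Take $C_0=C'+1$. If no $\delta$ had the required property, a sequence of counterexamples with $\delta_i\to0$ would contradict this bound.
\end{proof}

\section{Proof of the growth estimates}\label{4}

Fix $1<m\leq2$ and $2<\gamma<2\sqrt m$, and put $\beta:=\gamma/m$ and $\kappa:=2-\beta>0$. With $C_0$ from Proposition \ref{exp}, choose $\Lambda\geq2$ so large that
\begin{equation}\label{Lam}
64\cdot36^n\,C_0\,\Lambda^{2-\gamma}\leq\frac12,
\end{equation}
and let $\delta$ be the corresponding constant. In this section $C$ and $c$ may depend on $n$, $m$ and $\gamma$.

For a ball $B=B_x(r)$ define $\theta(B):=r^{-n}\V(x,r)$ and
\[
G_B(\sigma):=\sigma+\frac1m\left(\fint_Bh_{e^{2\sigma}}-n\sigma\right),\qquad
\ell(B):=\left(\int_{-\infty}^{\ln r}e^{\delta G_B}d\sigma\right)^{1/\delta}.
\]
Note that
\begin{equation}\label{Gp}
G_B'=1-\frac1m\fint_B(n-\alpha_{e^{2\sigma}}),\qquad|G_B'|\leq n .
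\end{equation}
By \eqref{hV}, $e^{G_B(\ln\rho)}$ is comparable to $\rho\left(\rho^{-n}\overline{\V}(x,r;\rho)\right)^{1/m}$. In particular $e^{G_B(\ln r)}$ is comparable to $r\theta(B)^{1/m}$. With \eqref{Gp} and Bishop's inequality this gives
\begin{equation}\label{ell}
c\,\rho^{1-n}\,\overline{\V}(x,r;\rho)\leq\ell(B)\leq Cr\qquad\text{for }0<\rho\leq r .
\end{equation}

\begin{lemma}\label{main}
Every ball $B$ of radius $r$ satisfies
\[
\fint_BS\leq C\,\theta(B)^{-\kappa}\,r^{\gamma-2}\,\ell(B)^{-\gamma}.
\]
\end{lemma}

\begin{proof}
For $K,R>0$ put $S_K:=\min\{S,K\}$ and
\[
\mathcal N(B):=\theta(B)^\kappa r^{2-\gamma}\ell(B)^\gamma\fint_BS_K .
\]
Let $\mathcal N$ be the supremum of $\mathcal N(B)$ over all balls of radius at most $R$. It is finite by \eqref{ell}. We show that each such ball $B=B_x(r)$ satisfies $\mathcal N(B)\leq C$ or $\mathcal N(B)\leq\mathcal N/2$. Then $\mathcal N\leq C$, and the lemma follows as $K,R\to\infty$.

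Suppose first that $\int_{\ln(\delta r)}^{\ln r}e^{\delta G_B}d\sigma\geq\delta\,\ell(B)^\delta$. Then $\ell(B)\leq Cr\theta(B)^{1/m}$ by \eqref{Gp}. Hence $\mathcal N(B)\leq C\theta(B)^2r^2\fint_BS$, which is at most $C$ by \eqref{HHL}.

Otherwise, let $\psi$ be the probability density on $(-\infty,\ln(\delta r)]$ proportional to $e^{\delta G_B}$. Then $\psi'=\delta G_B'\psi$ and $\int\psi G_B'=\delta^{-1}\psi(\ln(\delta r))\geq0$. In view of \eqref{Gp}, both conditions in \eqref{psi} hold. Let $Y$ be the function in Proposition \ref{exp}. For $y\in B_x(2r)$ and $B':=B_y(r/\Lambda)$, Jensen's inequality and $\delta<1/\Lambda$ give
\[
\ell(B')^\delta\geq(1-\delta)\ell(B)^\delta\int\psi\,e^{\delta(G_{B'}-G_B)}d\sigma\geq(1-\delta)\ell(B)^\delta\exp\left(\frac\delta m\fint_{B'}Y\right).
\]
We have $(1-\delta)^{1/\delta}\geq\frac14$, and $\theta(B')\geq3^{-n}\theta(B)$ by volume comparison. As $\gamma<3$ and $\kappa<2$, the inequality $\mathcal N(B')\leq\mathcal N$ implies
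\[
\fint_{B'}S_K\leq64\cdot9^n\Lambda^{2-\gamma}\,\mathcal N\,\theta(B)^{-\kappa}r^{\gamma-2}\ell(B)^{-\gamma}\exp\left(-\beta\fint_{B'}Y\right).
\]
By Fubini's theorem and doubling,
\[
\fint_BS_K\leq4^n\fint_{B_x(2r)}\left(\fint_{B_y(r/\Lambda)}S_K\right)dy .
\]
Now \eqref{expest} and \eqref{Lam} give $\mathcal N(B)\leq\mathcal N/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Let $B=B_p(R)$. Taking $\rho=R$ in \eqref{ell} shows that $R/\ell(B)\leq C/\theta(B)$. By Lemma \ref{main},
\[
\fint_BS\leq C\,\theta(B)^{-(\kappa+\gamma-2)}\,\ell(B)^{-2}.
\]
For $m$ close to $1$ we have $\kappa+\gamma-2\leq\varepsilon$. Since $\theta(B)\leq\omega_n$, \eqref{B1} follows from \eqref{ell}. To obtain \eqref{B2}, take $\rho=\sqrt{rR}$ and use \eqref{three}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A} (i) and (ii)]
Part (i) follows from \eqref{B2} with $r=1$ and with $\varepsilon/n$ in place of $\varepsilon$. For (ii), scale so that $S\geq2$. By \cite[Proposition 2.4]{LL}, which rests on \cite{Ge}, we then have
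\[
h_t\leq P_{t-1}h_1+\frac{n-2}2\ln t+C(n)\qquad\text{for }t\geq1 .
\]
Take $t=R$ and apply $P_{R^2}$ at $p$. By Lemma \ref{BMO} and \eqref{three},
\[
\overline{\V}(p,R;1)^2\geq cR^{2-n}\,\overline{\V}(p,R;\sqrt R)^2\geq cR^{2-n}\,\V(p,1)\V(p,R).
\]
Hence \eqref{B1} with $\rho=1$ gives, for $R\geq1$,
\[
\int_{B_p(R)}S\leq C(n,\varepsilon)\left(\frac{R^n}{\V(p,R)}\right)^{\varepsilon/n}\frac{R^{n-2}}{\V(p,1)}.\qedhere
\]
\end{proof}

We close this section with the examples for Remark \ref{sharp}. Collapsing spheres with large total scalar curvature were constructed earlier in \cite{X1,HHL}; the following family is explicit. For small $b>0$, let $F:[0,\infty)\to[0,1]$ be smooth, concave and nondecreasing, with $F(t)=2bt$ for $t\leq\frac1{4b}$ and $F(t)=1$ for large $t$. Put $w(x):=F(-\ln x)$ and
\[
g_b:=\frac{dx^2}{w}+x^2dy^2+\frac w{b^2}\,dz^2,\qquad0<x<1,\quad y,z\in\mathbb R/2\pi\mathbb Z .
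\]
Since $w=1$ near $0$, $w(1)=0$ and $w'(1)=-2b$, this extends to a smooth metric on $\mathbb S^3$. Its Ricci eigenvalues are $F'/x^2$ and, twice, $-F''/(2x^2)$. So $\Ric\geq0$ and
\[
\int_{\mathbb S^3}S=\frac{4\pi^2}b\int_0^\infty(F'-F'')\,dt=\frac{4\pi^2(1+2b)}b .
\]
The circle $\{x=1\}$ has length $2\pi$, and every point is within distance $\int_0^1w^{-1/2}dx\leq Cb^{-1/2}$ of it. Based at a point $p$ of this circle, $g_b$ converges smoothly to the flat $\mathbb S^1\times\mathbb R^2$ as $b\to0$. On $\mathbb S^3\times\mathbb R^{n-3}$ we therefore have $\V(p,1)\geq c$, while $\int_{B_p(R)}S\geq cR^{n-1}$ when $R$ is a fixed large multiple of $b^{-1/2}$.

\section{Proof of the sharp bound}\label{5}

Assume now that $S$ lies between two positive constants, and put $k:=n-2$. Constants may depend on $M$ and $p$. By \cite{Ge,KZ,An},
\begin{equation}\label{Gr}
\V(x,r)\leq Cr^k\qquad\text{for all }x\in M,\ r>0 .
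\end{equation}
Let $R_i\to\infty$ realize the upper limit in Theorem \ref{A} (iii). As $S$ is bounded, there is nothing to prove unless $\V(p,R_i)\geq cR_i^k$, which we assume. Let $M_i$ denote $M$ with the metric $R_i^{-2}g$ and the measure $\nu_i:=R_i^{-k}\mathrm{vol}_g$. After passing to a subsequence, $(M_i,\nu_i,p)$ converges to an $\RCD(0,n)$ space $(X,\nu,p)$.

\begin{proposition}\label{cone}
The space $(X,\nu)$ is $\RCD(0,k)$, and $\nu$ is a constant multiple of the Hausdorff measure $\mathcal H^k$.
\end{proposition}

We call $v=(v_i)$, with $v_i\in C_c^\infty(M_i)$, a \emph{test sequence} if the supports lie in balls $B_p(L)$ of fixed radius and $\|v_i\|_\infty$, $\|\nabla v_i\|_\infty$, $\|\Delta v_i\|_\infty$, $\|\nabla\Delta v_i\|_2$ are bounded. The index $i$ will be dropped. Since $\|\nabla^2v\|_2\leq\|\Delta v\|_2$, test sequences form an algebra. If $u^1,\dots,u^N$ are bounded in $L^2\cap L^\infty$ and $\tau_j>0$ are fixed, then a smooth function of the $P_{\tau_j}u^j$ is a test sequence whenever its supports stay bounded. Starting from Lipschitz cut-off functions, we obtain in this way test sequences $0\leq\chi_L\leq1$ with $\chi_L=1$ on $B_p(2L)$, $|\nabla\chi_L|\leq C/L$ and $|\Delta\chi_L|\leq C/L^2$. If test sequences $v$ and $w$ converge uniformly, then $\Delta v$ and $\langle\nabla v,\nabla w\rangle$ converge strongly in $L^2$ to the corresponding quantities on $X$; see \cite{GMS,AH}.

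For test sequences $\zeta,v,w$, integration by parts gives
\begin{align*}
\int\zeta Q_s(v,w)={}&\int(P_s\zeta-\zeta)\langle\nabla v,\nabla w\rangle+\int(P_sv-v)\,\mathrm{div}(\zeta\nabla w)\\
&+\int(P_sw-w)\,\mathrm{div}(\zeta\nabla P_sv).
\end{align*}
By the spectral theorem, $s^{-1}(P_sv-v)-\Delta v$ and $\Delta(P_sv-v)$ are $O(\sqrt s)$ in $L^2$, and $\nabla(P_sv-v)$ is $O(s)$. Hence, as $s\to0$, uniformly in $i$,
\begin{equation}\label{Gam}
\frac1s\int\zeta Q_s(v,w)=\Gamma(\zeta;v,w)+o(1),
\end{equation}
where
\[
\Gamma(\zeta;v,w):=\int\left(\Delta\zeta\langle\nabla v,\nabla w\rangle+\Delta v\langle\nabla\zeta,\nabla w\rangle+\Delta w\langle\nabla\zeta,\nabla v\rangle+2\zeta\Delta v\Delta w\right).
\]
In view of \eqref{cons}, we also have
\begin{equation}\label{Bdef}
\mathcal B(\zeta,v):=\int\zeta\langle\nabla h_s,\nabla v\rangle=\int\zeta\langle\nabla h_s,\nabla P_sv\rangle+o(1).
\end{equation}

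\begin{proof}[Proof of Proposition \ref{cone}]
By \eqref{Gr}, the function $\varphi_s:=h_s-\frac k2\ln s$ is bounded above on $M$, uniformly in $s$. Proposition \ref{mono} with $R=R_i$ then shows that
\[
\int_{r^2}^\infty\frac{D(t,r\sqrt t)}{r\sqrt t}\,\frac{dt}t<\infty\quad\text{for each }r>0,\qquad\text{and}\qquad P_{R_i^2}\varphi_{R_i}(p)\geq-C .
\]
From now on all quantities are computed on $M_i$, with heat kernels taken relative to $\nu_i$. This only rescales the time variables in $\varphi_s$ and in $D(t,s)/s$. The second inequality says that $\varphi_{1/R_i}$ is bounded in $L^1(B_p(L))$ for each $L$. The first, with $\xi=r\sqrt t$, implies that $R_iD(t,\xi/R_i)\to0$ locally in measure in $(t,\xi)\in(0,\infty)^2$. Along a subsequence it converges to zero almost everywhere.

Fix a pair $(t,\xi)$ where this happens, and $L\geq1$. Put $s:=\xi/R_i$, $T:=t+s$ and $F:=\chi_Lf_T$, which is a test sequence. The Gaussian bounds give $Q_s(f_T-F)=O(s^2)$ on $B_p(L)$, and $H_t(p,\cdot)$ is bounded below there. So $D(t,s)=o(s)$ implies
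\begin{equation}\label{small}
\int_{B_p(L)}Q_s(TF-sf_{x,s})(x)\,d\nu_i(x)=o(s).
\end{equation}

We first claim that
\begin{equation}\label{alk}
\alpha_s\to k\quad\text{and}\quad\Delta F\to\frac k{2t}\qquad\text{in }L^2(B_p(L)).
\end{equation}
By \eqref{small}, \eqref{BL} and \eqref{id}, $\alpha_s-2T\Delta P_sF\to0$ in $L^2(B_p(L))$. Thus $\alpha_{\xi/R_i}$ converges in $L^2_{\rm loc}$ to the function $2t\Delta f_t$ on $X$. The sequence does not involve $t$, and the limit does not involve $\xi$. By Fubini's theorem, the limit is one and the same function $\alpha$ for almost all $(t,\xi)$. Therefore, for every $\xi>0$,
\[
C-\varphi_{1/R_i}\geq\varphi_{\xi/R_i}-\varphi_{1/R_i}=\int_1^\xi(\alpha_{\xi'/R_i}-k)\frac{d\xi'}{2\xi'}\longrightarrow\frac{\alpha-k}2\ln\xi .
\]
For each nonnegative $\zeta\in C_c(X)$, it follows that $\ln\xi\int\zeta(\alpha-k)\,d\nu$ is bounded above independently of $\xi\in(0,\infty)$. Hence $\alpha=k$, which proves \eqref{alk}.

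Next we show that $\mathcal B(\zeta,v)\to0$ for all test sequences. Choose $L$ so that $\zeta$ and $v$ are supported in $B_p(L)$. By \eqref{small}, \eqref{spec} and the Cauchy-Schwarz inequality for $Q_s$,
\[
\int\zeta(x)\,Q_s(TF-sf_{x,s},v)(x)\,d\nu_i(x)=o(s).
\]
Using \eqref{Qf}, \eqref{Gam}, \eqref{Bdef} and then \eqref{alk}, we obtain
\begin{align*}
\mathcal B(\zeta,v)&=\int\zeta\Delta v-t\,\Gamma(\zeta;v,F)+o(1)\\
&=\left(1-\frac k2\right)\int\zeta\Delta v-t\int\left(\Delta\zeta\langle\nabla v,\nabla F\rangle+\Delta v\langle\nabla\zeta,\nabla F\rangle\right)+o(1).
\end{align*}
The last line is symmetric in $\zeta$ and $v$, so $\mathcal B(\zeta,v)-\mathcal B(v,\zeta)\to0$ for every pair of test sequences. Applied to the pair $\chi_L$ and $\zeta v$, this gives
\[
\mathcal B(\zeta,v)+\mathcal B(v,\zeta)=\mathcal B(\chi_L,\zeta v)=\mathcal B(\zeta v,\chi_L)+o(1)=o(1).
\]
Hence $\mathcal B(\zeta,v)\to0$.

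Finally, let $\zeta\geq0$, $v$ and $\lambda$ be uniformly convergent test sequences. Expanding $Q_s(v-2\lambda(x)sf_{x,s})(x)\geq0$ by \eqref{Qf}, we have
\[
\frac1sQ_s(v)\geq4\lambda\left(\Delta P_sv-\langle\nabla h_s,\nabla P_sv\rangle\right)-2\lambda^2\alpha_s .
\]
Multiply by $\zeta$, integrate, and let $i\to\infty$. Since $\mathcal B(\zeta\lambda,v)\to0$, the limit functions on $X$ satisfy
\[
\Gamma(\zeta;v,v)\geq\int\zeta\left(4\lambda\Delta v-2k\lambda^2\right)d\nu .
\]
The available limits include $\chi_LP_\tau u$ for every compactly supported Lipschitz $u$. These are dense in $L^2$, so we may take $\lambda=\Delta v/k$:
\begin{equation}\label{BE}
\frac12\Gamma(\zeta;v,v)\geq\frac1k\int\zeta(\Delta v)^2d\nu .
\end{equation}
Letting $L\to\infty$ removes the cut-off functions. The span of the functions $P_\tau u$ is a core for $\Delta$, so \eqref{BE} holds for all $v$ in the domain of $\Delta$. It also holds for all $\zeta\geq0$ in this domain with $\zeta$ and $\Delta\zeta$ bounded: take $P_\tau u$, let $u\to\zeta$ boundedly in $L^2$, and then let $\tau\to0$. This is the weak Bochner inequality in dimension $k$. By \cite{EKS}, an $\RCD(0,n)$ space satisfying it is $\RCD(0,k)$.

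By \eqref{Gr}, $\nu(B_x(r))\leq Cr^k$. According to \cite{BGHZ}, the measure of an $\RCD(0,k)$ space with almost everywhere finite $k$-dimensional density is a constant multiple of $\mathcal H^k$.
\end{proof}

It remains to apply the Gauss-Bonnet theorem at the regular points of $X$.

\begin{lemma}\label{GB}
Suppose that $r_i\to\infty$ and that $(M,r_i^{-2}g,x_i)$ converges to $\mathbb R^k$. Then
\[
\limsup_{i\to\infty}\frac1{r_i^k}\int_{B_{x_i}(r_i)}S\leq8\pi\omega_k .
\]
\end{lemma}

\begin{proof}
By \cite{CC}, there are uniformly Lipschitz harmonic maps $u_i:B_{x_i}(4r_i)\to\mathbb R^k$, with $u_i(x_i)=0$, such that $u_i/r_i$ converges to an isometry and the mean of
\[
e_i:=\sum_{a,b}|\langle\nabla u_i^a,\nabla u_i^b\rangle-\delta_{ab}|+r_i^2|\nabla^2u_i|^2
\]
tends to zero. The maximal inequality and \eqref{Gr} provide $E_i\subset B_{x_i}(r_i)$, with complement of volume $o(r_i^k)$, such that $\fint_{B_y(\rho)}e_i\to0$ uniformly for $y\in E_i$ and $\rho\leq r_i$.

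Let $y_i\in E_i$ and $\rho_i=o(r_i)$. By the product lemma \cite[Lemma 2.1]{KW}, a subsequence of $(M,\rho_i^{-2}g,y_i)$ converges to a product $\mathbb R^k\times\Sigma$, and $(u_i-u_i(y_i))/\rho_i$ converges to the projection onto $\mathbb R^k$. By \cite[Section 4]{An}, if such a product is a limit of $n$-manifolds with $\Ric\geq0$ and $S\geq S_0>0$, then $\mathrm{diam}\,\Sigma\leq C(n)/\sqrt{S_0}$. So $\Sigma$ is compact when $\rho_i=1$, and it is a point when $\rho_i\to\infty$.

It follows that there is $L$ such that, for all large $i$,
\begin{equation}\label{bil}
|u_i(y)-u_i(z)|\geq\tfrac12d(y,z)\quad\text{if }y\in E_i,\ z\in B_{x_i}(r_i),\ d(y,z)\geq L .
\end{equation}
Indeed, otherwise there are violating pairs with $\rho_i:=d(y_i,z_i)\to\infty$. They have $\rho_i=o(r_i)$ because $u_i/r_i$ converges to an isometry, and they produce two distinct points of $\Sigma$.

Divide $\mathbb R^k$ into closed unit cubes. Let $K_i$ be any cube containing a point $u_i(y_i)$ with $y_i\in E_i$, and put $\Omega_i:=u_i^{-1}(K_i)\cap B_{x_i}(r_i)$. We claim that
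\begin{equation}\label{cube}
\limsup_{i\to\infty}\int_{\Omega_i}S\leq8\pi .
\end{equation}
By \eqref{bil}, $\Omega_i$ stays within bounded distance of $y_i$. Take a limit $\mathbb R^k\times\Sigma$ of $(M,g,y_i)$ along a subsequence realizing the upper limit. If the sequence collapses, then $\V(\Omega_i)\to0$ and the claim is clear.

Otherwise, since $0\leq\Ric\leq\sup S$, the singular set of the limit has codimension at least four \cite{CN}. It is invariant under translations of $\mathbb R^{n-2}$, so it is empty. By \cite{A}, the metrics converge in $C^{1,\tau}$ and weakly in $W^{2,q}$ for all $\tau<1$ and $q<\infty$. Hence the scalar curvatures converge weakly, and $\Sigma$ is a closed connected surface with a $W^{2,q}$ metric. Every limit point of $\Omega_i$ lies in $K\times\Sigma$, where $K$ is a unit cube. Thus the left side of \eqref{cube} is at most $\int_\Sigma S_\Sigma=4\pi\chi(\Sigma)\leq8\pi$.

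As the choice of $K_i$ was arbitrary, \eqref{cube} holds uniformly over the cubes which meet $u_i(E_i)$. Their number is at most $(\omega_k+o(1))r_i^k$, and the complement of $E_i$ contributes $o(r_i^k)$ to the integral.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A} (iii)]
Here $S$ is the scalar curvature of the original metric $g$. By Proposition \ref{cone}, a subsequence of the measures $S\nu_i$ converges weakly to $\varrho\,\mathcal H^k$ with $\varrho$ bounded. Since $(X,\mathcal H^k)$ is $\RCD(0,k)$, it follows from \cite{DG} that $\mathcal H^k(B_p(1))\leq\omega_k$, and that almost every point has density one and tangent cone $\mathbb R^k$.

Let $x$ be such a point which is also a Lebesgue point of $\varrho$. A diagonal choice gives $x_i\in M$ and $r_i\to\infty$ as in Lemma \ref{GB}, with
\[
r_i^{-k}\int_{B_{x_i}(r_i)}S\to\omega_k\,\varrho(x).
\]
Hence $\varrho\leq8\pi$ almost everywhere, and
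\[
\lim_{i\to\infty}\frac1{R_i^k}\int_{B_p(R_i)}S=\int_{B_p(1)}\varrho\,d\mathcal H^k\leq8\pi\omega_k .\qedhere
\]
\end{proof}

\end{document}
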